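# Limit laws for maxima of stationary Gaussian random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the maximum, and of the low temperature free energy, of a stationary Gaussian random field on an arbitrary compact group, at the scale of the standard deviation of the field. Up to an error $\varepsilon$, they are those of the maximum of a stationary Gaussian field on the same group with smaller increments and with rank bounded in terms of $\varepsilon$ alone. No mixing or decay of correlations is assumed. Central limit theorems follow for quasirandom groups and for groups generated by small involutions. In application, the free energy of a Gaussian spin glass on an arbitrary hypergraph with no dominant spin is either superconcentrated or asymptotically normal. On $\mathbb Z^d$ we also get an orthomartingale approximation and a weak invariance principle.

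## 1. Introduction

Let $G$ be a compact metrizable group, finite or not, with Haar probability $dg$, acting continuously by orthogonal transformations on a Euclidean space $H$. Let $J$ be a standard Gaussian vector in $H$ and let $x\in H$. The random field
$$X_g=\langle J,gx\rangle,\qquad g\in G,$$
is centred, Gaussian and *stationary*, i.e. its law is invariant under left translations. Its variance is $|x|^2$, and its *rank* is the dimension of the span of the $X_g$. Every continuous centred stationary Gaussian field of finite rank has this form, and the word *field* will refer to these. For finite $G$ the rank is always finite.

We study the free energy and the maximum,
$$F_x^\beta(J)=\frac1\beta\log\int_G e^{\beta X_g}\,dg\quad(0<\beta<\infty),\qquad F_x^\infty(J)=\max_{g\in G}X_g .\tag1$$
They are convex, $G$-invariant and $|x|$-Lipschitz functions of $J$. Hence $\bar F=F-EF$ is subgaussian and $\|\bar F\|_2\le|x|$. A sequence of such functionals is called *superconcentrated* if $\|\bar F\|_2=o(|x|)$ (cf. [C14]). We write $W$ for the quadratic Wasserstein distance between laws and $\operatorname{sd}$ for the standard deviation.

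For sums of a stationary field on $\mathbb Z^d$, limit theorems are obtained by approximation with a simpler field. Volný [V17], extending Gordin's method [Go69], characterized the regular functions which admit a martingale-coboundary decomposition
$$f=\sum_{S\subset\{1,\dots,d\}}\ \prod_{q\notin S}(I-U_{\epsilon_q})g_S .\tag2$$
Here the $U_{\epsilon_q}$ are the coordinate shifts and $g_S$ is a martingale difference in the directions of $S$. Ergodicity of the action does not force a normal limit [WaWo13], while ergodicity of one generator does [V15]. This raises the question of which limits can occur and what makes them non-normal [GLV24].

We ask the same question for the non-additive functionals (1), where no approximating stationary martingale is given in advance. The classical theorems on Gaussian maxima ([B64], [MY75]; see also [LiM26]) assume a specific decay of the covariance. They do not apply to spin glasses, which are the fields on $G=\{-1,1\}^V$. For lattice spin glasses the variance of the free energy is of the order of the volume [WeA90]. Chen, Dey and Panchenko [ChDP17] proved a central limit theorem (CLT) for even mixed $p$-spin models with an external field, using disorder chaos results particular to these models. Chatterjee [C19] proved one for the random field Ising model and asked about the lattice spin glass, for which decay of correlations is known only at high temperature.

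The aim of this paper is to answer the question for all fields. By Theorem 2, a non-normal limit can only come from representations of $G$ of bounded dimension, and it is again the law of a stationary Gaussian maximum. Theorem 6 deduces two CLTs. In Section 3 we treat spin glasses with arbitrary interaction hypergraphs and variances (Theorem 7, Corollary 8) and then return to (2) (Theorem 9).

We give no rate of convergence. Under superconcentration the limit at our scale is zero, and finer scales are not studied. Non-Gaussian couplings and deterministic external fields are not covered.

## 2. Main results

Let $\beta<\infty$ and $F=F_x^\beta$. A *Gibbs sample* is a random element $g\in G$ whose conditional law given $J$ is $e^{\beta(X_g-F)}dg$. We have
$$\nabla F=E(gx\mid J),\qquad \nabla^2F=\beta\operatorname{Cov}(gx\mid J).$$

**Proposition 1.** *Let $\tau=g^{-1}J$. For every polynomial $P$ on $H$,*
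$$\operatorname{Var}P(\tau)\le E|\nabla P(\tau)|^2.\tag3$$
*For all $\beta\in(0,\infty]$, $x,x'\in H$ and $\lambda\in\mathbb R$,*
$$E\exp\big(\lambda(\bar F^\beta_x-\bar F^\beta_{x'})\big)\le e^{\lambda^2|x-x'|^2/2},\qquad \|\bar F^\beta_x-\bar F^\beta_{x'}\|_2\le|x-x'|.\tag4$$

*Proof.* Substitute $J=g\tau$ in the joint law of $(J,g)$. As $F$ is invariant, $\tau$ has a density proportional to
$$\exp\big(-|\tau|^2/2+\beta\langle\tau,x\rangle-\beta F(\tau)\big).$$
As $F$ is convex, the Hessian of the exponent is at most $-I$. For such densities (3) is the Brascamp–Lieb inequality [BrL76]. It also holds for the exponential tilts of this density, whence $E\exp\langle v,\tau-E\tau\rangle\le e^{|v|^2/2}$.

Put $x_t=x'+t(x-x')$ and let $\tau_t$ correspond to $x_t$. Then $\frac d{dt}F^\beta_{x_t}=E(\langle\tau_t,x-x'\rangle\mid J)$. Integration in $t$ and Jensen's inequality give (4). The case $\beta=\infty$ is a limit. ∎

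The substitution above is the gauge transformation of spin glass theory [N01]. Gauge symmetry is also combined with the Brascamp–Lieb inequality in [Ph26, Appendix A.6].

**Theorem 2.** *For every $\varepsilon>0$ there is an $R<\infty$ with the following property. Let $X$ be a field of variance $1$ on any $G$, and let $F=F_x^\beta$ with $R\le\beta\le\infty$. Then there are an integer $1\le r\le R$ and a field $\xi$ on $G$, of rank at most $r$ and variance at most $1$, such that*
$$\|\xi_g-\xi_h\|_2\le\|X_g-X_h\|_2+\varepsilon/r\quad\text{for all }g,h\in G,\tag5$$
$$W\big(\bar F,\ \max_G\xi-E\max_G\xi\big)\le\varepsilon .\tag6$$

In general $\xi$ is not a truncation of $X$. For $X_\sigma=n^{-1/2}\sum_{i\le n} J_i\sigma_i$ on $\{-1,1\}^n$ and large $n$, we can take for $\xi$ a normal variable not depending on $\sigma$, although $X$ has no constant component. In the proof, the Gaussian vector which defines $\xi$ is a limit of nonlinear polynomials in $J$.

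We argue by compactness. Fix a sequence of actions of groups $G_n$ on spaces $H_n$ with Gaussian vectors $J_n$, and a free ultrafilter on $\mathbb N$. All limits in $n$ are taken along this ultrafilter.

To each tight sequence of real functions of $J_n$ attach one coordinate of a product of real lines, and call it the *limit* of the sequence. Give each finite family of coordinates the limit of the corresponding joint laws. By Kolmogorov's theorem this defines a probability space. The group $\Gamma=\prod_nG_n$ acts on it by measure preserving permutations of the coordinates.

Let $\mathcal C_k$ consist of the limits of $L^2$-bounded sequences from the $k$-th Wiener chaos. By hypercontractivity all moments of such sequences converge. The spaces $\mathcal C_k$ are mutually orthogonal, and they are closed because they are ultraproducts of Hilbert spaces. For $k\ge1$ let $\mathcal P_k$ consist of the elements of $\mathcal C_k$ orthogonal to all products $AB$ with $A\in\mathcal C_j$, $B\in\mathcal C_{k-j}$, $0<j<k$. Put $\mathcal P=\bigoplus_k\mathcal P_k$.

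A *block* is a finite dimensional $\Gamma$-invariant subspace of some $\mathcal P_k$. The closed span $\mathcal P_c$ of all blocks is an orthogonal sum of blocks. It contains every finite dimensional invariant subspace of $\mathcal P$, since the projections onto the $\mathcal P_k$ commute with $\Gamma$.

**Lemma 3.**

(a) *$\mathcal P$ is a Gaussian Hilbert space. If $Y\in\mathcal P_k$ and $Y'\in\mathcal P_l$ are limits of chaos elements $Y_n$ and $Y_n'$, then in every $L^p$, $p<\infty$,*
$$\langle\nabla Y_n,\nabla Y'_n\rangle\to kE(YY'),\qquad\|\nabla^2Y_n\|_{op}\to0.\tag7$$

(b) *A limit of centred $G_n$-invariant functions with bounded Lipschitz constants is measurable with respect to $\mathcal P_c$.*

(c) *An orthonormal basis of a block is a limit of vectors $Y_n$ of chaos elements such that*
$$Y_n(gJ)=\rho_n(g)Y_n(J),\qquad g\in G_n,\ J\in H_n,\tag8$$
*where $\rho_n$ is a continuous orthogonal representation of $G_n$.*

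Without the group, decompositions of Gaussian polynomials into nearly normal ones are known; see [DeS14] and [HMP23]. The Hessian estimate in (7) is from [NoPR09]. The end of the proof of (b) is the classical description of the invariant functions of a Gaussian action.

*Proof.* (a) Write $Y_n=I_k(f_n)$ as a multiple Wiener–Itô integral with a symmetric kernel. We have $E\,Y_nI_j(u)I_{k-j}(v)=k!\langle f_n,u\otimes v\rangle$. Thus $Y\in\mathcal P_k$ means that for $0<j<k$ the norm of $f_n$ as an operator $H_n^{\otimes j}\to H_n^{\otimes(k-j)}$ tends to $0$. Consequently the contractions $f_n\otimes_jf'_n$, $0<j<k$, tend to $0$ for every bounded sequence of kernels $f_n'$.

By [NuP05] and [PT05], a vector of multiple integrals of fixed orders has a Gaussian limit if its covariances converge and these self-contractions tend to $0$. So $\mathcal P$ is Gaussian.

By the product formula, $\langle\nabla Y_n,\nabla Y_n'\rangle-kE(Y_nY_n')$ is a fixed linear combination of multiple integrals of the contractions $f_n\otimes_jf_n'$ with $0<j<\max(k,l)$, where $f'_n$ is the kernel of $Y_n'$. Likewise
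$$E\|\nabla^2Y_n\|_{op}^4\le E\|(\nabla^2Y_n)^2\|_{HS}^2\le C_k\sum_{0<j<k}\|f_n\otimes_jf_n\|^2 .$$
With hypercontractivity this proves (7).

(b) Each $\mathcal C_k$ is $\mathcal P$-measurable, by induction on $k$. Indeed, a product $AB$ as above lies in $\bigoplus_{j\le k}\mathcal C_j$, so its component in $\mathcal C_k$ is $\mathcal P$-measurable. These components span a dense subspace of $\mathcal C_k\ominus\mathcal P_k$.

The chaos components of order above $k$ of an $L$-Lipschitz function have total variance at most $L^2/k$. So the limit $F$ in question is $\mathcal P$-measurable. Let $\phi_j\in\mathcal P^{\otimes j}$ be its symmetric Wiener–Itô kernels over $\mathcal P$. They are $\Gamma$-invariant because $F$ is. Regard $\phi_j$ as an operator $\mathcal P^{\otimes(j-1)}\to\mathcal P$. Then $\phi_j\phi_j^*$ is compact and commutes with $\Gamma$, so its eigenspaces with nonzero eigenvalues lie in $\mathcal P_c$. Hence $\phi_j\in\mathcal P_c^{\otimes j}$.

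(c) Let $\Pi_n$ be the projection onto the span of arbitrary representatives of the basis. We have $\sup_g\|g\Pi_ng^{-1}-\Pi_n\|\to0$, since otherwise some element of $\Gamma$ would move the block. The Haar average of $g\Pi_ng^{-1}$ therefore commutes with $G_n$ and is within $o(1)$ of $\Pi_n$. The same holds for its spectral projection corresponding to $(1/2,1]$, which thus has the rank of $\Pi_n$. Apply this projection to the representatives and orthonormalize. ∎

We fix a decomposition of $\mathcal P_c$ into blocks and apply (c) to each of them. This gives independent standard normal coordinates $Y^i\in\mathcal P_{k_i}$ with representatives $Y_n^i$. On vectors $b=(b_i)$, $\rho_n(g)$ acts block by block. We put $|b|_*^2=\sum_ik_ib_i^2$.

**Lemma 4.** *Let $x_n\in H_n$ be bounded, $\beta_n<\infty$ and $F_n=F_{x_n}^{\beta_n}$. Let $g$ be the Gibbs sample and $F$ the limit of $\bar F_n$. There is a nonrandom vector $b$ with $|b|_*\le\lim|x_n|$ such that for every $i$*
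$$\langle gx_n,\nabla Y_n^i\rangle-k_i(\rho_n(g)b)_i\to0\quad\text{in }L^2.\tag9$$
*If $p_i$ is the limit of $E((\rho_n(g)b)_i\mid J_n)$, then $F$ has the weak partial derivatives*
$$\partial_iF=E(p_i\mid\mathcal P_c).\tag{10}$$

*Proof.* Fix a block. Differentiating (8) at $\tau=g^{-1}J_n$ in the direction $x_n$ gives
$$(\partial_{gx_n}Y_n)(J_n)=\rho_n(g)\,(\partial_{x_n}Y_n)(\tau).$$
The function $D_n=\max_{|c|=1}\|\nabla^2\langle c,Y_n\rangle\|_{op}$ is invariant, so $D_n(\tau)=D_n(J_n)$. By (3) and (7),
$$\operatorname{Var}\,(\partial_{x_n}Y^i_n)(\tau)\le|x_n|^2ED_n(J_n)^2\to0 .$$
This is (9) with $k_ib_i=\lim E(\partial_{x_n}Y_n^i)(\tau)$. The vectors $k_i^{-1/2}\nabla Y_n^i$ are asymptotically orthonormal by (7). Bessel's inequality shows that these limits are finite and that $|b|_*\le\lim|x_n|$.

For a polynomial $\varphi$ in finitely many coordinates, Gaussian integration by parts gives
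$$E\big[\langle\nabla F_n,\nabla Y_n^i\rangle\varphi(Y_n)\big]=E\Big[\bar F_n\Big(k_iY_n^i\varphi(Y_n)-\sum_j\partial_j\varphi(Y_n)\langle\nabla Y_n^j,\nabla Y_n^i\rangle\Big)\Big].$$
By (7) and (9) the limit reads $E[p_i\varphi]=E[F(Y^i\varphi-\partial_i\varphi)]$, which is (10). ∎

**Lemma 5.** *Fix $i$ and $L$, and put $V_n=\nabla Y_n^i$. There is a $C$, independent of $n$, such that for smooth convex $L$-Lipschitz functions $f,f'$ on $H_n$ with bounded Hessians,*
$$E\,\nabla^2f(V_n,V_n)\le C,\qquad E\langle V_n,\nabla(f-f')\rangle^2\le C\sup|f-f'|.\tag{11}$$
*If $\beta_n\to\infty$ in Lemma 4, then*
$$\langle\nabla F_n,V_n\rangle-k_i(\rho_n(g)b)_i\to0\quad\text{in }L^2.\tag{12}$$

*Proof.* Let $\partial=\langle V_n,\nabla\,\cdot\,\rangle$. We have
$$E\,\partial u=k_iE(Y_n^iu),\qquad \partial^2u=\nabla^2u(V_n,V_n)+\nabla^2Y_n^i(V_n,\nabla u).$$
Taking $u=\partial f$ in the first identity gives the first bound. By convexity we then have $E|\partial^2f|\le C$ and $E|\partial^2f'|\le C$. For $u=f-f'$,
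$$E(\partial u)^2=E\big[u\,(k_iY_n^i\,\partial u-\partial^2u)\big],$$
and the second bound follows. Finally,
$$E\operatorname{Var}(\langle gx_n,V_n\rangle\mid J_n)=\beta_n^{-1}E\,\nabla^2F_n(V_n,V_n)\to0,$$
so (9) implies (12). ∎

*Proof of Theorem 2.* Suppose that for some $\varepsilon$ and every $n$ there is a counterexample $(G_n,H_n,x_n,\beta_n)$ with $R=n$. Since $F^\beta_x\to F^\infty_x$ in $L^2$, after decreasing $\varepsilon$ we can suppose $n\le\beta_n<\infty$.

Let $F$ and $b$ be given by Lemma 4. If $\mathcal P_c=\{0\}$ then $F=0$, and $\xi=0$ gives a contradiction. Otherwise choose a finite nonempty family of blocks such that the part $b'$ of $b$ outside it satisfies $|b'|_*<\varepsilon$. Let $y=\lim y_n\in\mathbb R^r$ be the coordinates of this family and let $z$ denote the other coordinates. Unless another block is mentioned, $\rho_n$ is the representation on $\mathbb R^r$. The groups $\rho_n(G_n)$ converge in the Hausdorff metric to a closed subgroup $K\subset O(r)$.

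*Step 1. An enlarged field.* For an $r\times r$ matrix $M$, with $\langle M,u\rangle=\operatorname{tr}M^Tu$, put
$$F_n(J,M)=\frac1{\beta_n}\log\int\exp\beta_n\big(\langle J,gx_n\rangle+\langle M,\rho_n(g)\rangle\big)\,dg .$$
It is convex and $\sqrt r$-Lipschitz in $M$. So is a version of the limit $F(M)$ of $F_n(J_n,M)-EF_n(J_n,0)$, and $F(0)=F$.

Let $Z$ be an independent standard Gaussian matrix and $Q$ a symmetric positive definite matrix. Let $G_n$ act on matrices by left multiplication by $\rho_n$. Then $F_n(J_n,ZQ)$ is the free energy (1) of the vector $(x_n,Q)\in H_n\oplus\mathbb R^{r\times r}$. After subtraction of $EF_n(J_n,0)$, its limit is $F(ZQ)$.

The enlargement only adds to $\mathcal P$ and $\mathcal P_c$ the block spanned by the entries of $Z$. Indeed, for $k\ge2$ the kernels representing an element of $\mathcal P_k$ have vanishing contractions with the new coordinate vectors. By Lemma 3(b) and continuity, each $F(M)$ is thus a function of $(y,z)$.

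For the enlarged field, Lemma 4 gives a vector of the form $(\tilde b,Q)$. The vector $\tilde b$ does not depend on $Q$. To see this, note that the laws of $(J_n,ZQ,g)$ for two values of $Q$ are equivalent, with a density which is a fixed function of the matrix coordinate. The convergence (9) in probability therefore passes from one law to the other.

On every block, $\tilde b$ and $b$ have the same norm. Take $Q=tI$ and apply (11), for fixed $Z$, to $F_n(\cdot,tZ)$ and $F_n(\cdot,0)$. Let $\tilde g,g$ be the two Gibbs samples. By (12), on the given block,
$$\lim E|\rho_n(\tilde g)\tilde b-\rho_n(g)b|^2\le Ct,$$
and $t>0$ is arbitrary. We write $a\in\mathbb R^r$ for the $y$-part of $\tilde b$. Thus $|a|\le1$.

*Step 2. The gradient.* From now on $g$ is the Gibbs sample of the enlarged field. By (12) for the new block,
$$\rho_n(g)-\nabla_MF_n(J_n,ZQ)\to0\quad\text{in }L^2.\tag{13}$$
Hence the limit $\kappa$ of $\nabla_MF_n(J_n,ZQ)$ belongs to $K$. It is a subgradient of the convex function $F(\cdot)$ at the independent point $ZQ$, which has a density. So $\kappa=\nabla F(ZQ)$ almost surely.

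Now (10) gives $\nabla_yF=(\nabla_MF)a$. The derivative of $F$ in each direction $(v,-va^T)$ of the variables $(y,M)$ therefore vanishes, and
$$F(M)=\Psi(M+ya^T,z),\tag{14}$$
where $\Psi(\cdot,z)$ is convex and its gradient $\nabla\Psi$ lies in $K$ almost everywhere. By (10) and Step 1 we also have $E|\nabla_zF(ZQ)|_*^2\le|b'|_*^2$.

*Step 3. An approximate Euler identity.* Put $A=ZQ+ya^T$. We claim that
$$\operatorname{sd}\big(\Psi(A,z)-\langle A,\nabla\Psi(A,z)\rangle\big)\le|b'|_* .\tag{15}$$

Condition $F(ZQ)$ on $Z$, $y$ and finitely many further blocks, and truncate its Hermite expansion at some total degree. The resulting polynomial $\Phi$ is $\Gamma$-invariant. Hence its average $\Phi_n$ over the action of $G_n$ on these variables converges to $\Phi$ coefficientwise. Apply (3), for the enlarged field, to
$$P(J,Z)=\Phi_n(Z,Y_n(J))-\operatorname{tr}\big(ZQ+y_n(J)a^T\big).$$
For fixed $g$ we have, by (8),
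$$P\circ g^{-1}=\Phi_n(Z,Y_n)-\langle ZQ+y_na^T,\rho_n(g)\rangle .$$
The value of this function at $(J_n,Z)$ is $P(\tau)$, and the norm of its gradient there is $|\nabla P(\tau)|$. Passing to the limit with (7) and (13), we get
$$\operatorname{Var}(\Phi-\langle A,\kappa\rangle)\le E\big(|\nabla_Z\Phi-\kappa Q|^2+|\nabla_y\Phi-\kappa a|_*^2+|\nabla_z\Phi|_*^2\big).$$

The partial derivatives of $\Phi$ are orthogonal projections of those of $F(ZQ)$. The last term thus contributes at most $|b'|_*^2$. As the degree and the family of blocks increase, $\Phi\to F(ZQ)$ in $L^2$, and the first two terms tend to $0$ by Step 2. This proves (15).

*Step 4. Identification of $F$.* The matrix $A$ is independent of $z$. Its rows are independent centred Gaussian vectors with covariance $Q^2+aa^T$. For $0<s\le1$, the matrix $A/s$ has a law of the same kind with another $Q$. Therefore (15) holds for $A/s$, and it says that the derivative of $s\mapsto s\Psi(A/s,z)$ has standard deviation at most $|b'|_*$. Consequently
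$$\operatorname{sd}\big(\Psi(A,z)-s\Psi(A/s,z)\big)\le|b'|_* .\tag{16}$$

By convexity and the Lipschitz bound, the limit
$$\psi(M)=\lim_{s\to0}s\Psi(M/s,z)=\lim_{s\to0}sF(M/s)$$
exists. It is nonrandom because $\operatorname{Var}F(M/s)\le1$. It satisfies $\psi(uM)=\psi(M)$ for $u\in K$, because $EF_n(J_n,\cdot)$ is invariant under $\rho_n(G_n)$. Since $\nabla\Psi\in K$, there is a $u_0\in K$ such that for all $M$
$$\langle M,u_0\rangle\le\psi(M)\le\max_{u\in K}\langle M,u\rangle .$$
By invariance, $\psi(M)=\max_{u\in K}\langle M,u\rangle$. Letting $s\to0$ in (16), and then $Q\to0$, we obtain
$$\operatorname{sd}\Big(F-\max_{u\in K}\langle y,ua\rangle\Big)\le|b'|_*<\varepsilon.\tag{17}$$

*Step 5. The increments.* Let $h_n\in G_n$ and $u=\lim\rho_n(h_n)$. The change of variable $g\mapsto gh_n$ shows that the free energy of the vector $(h_nx_n,tI)$ is $F_n(J_n,tZ\rho_n(h_n))$. By (4),
$$\operatorname{sd}\big(F(tZ)-F(tZu)\big)\le\lim|x_n-h_nx_n| .$$
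Put $O=\nabla\psi(Z)\in K$, and note that $\nabla\psi(Zu)=Ou$. For a unit vector $c$, the variable $\langle y,Oc\rangle$ is standard normal. By (14) and integration by parts in $y$, its covariance with $F(tZ)-F(tZu)$ is
$$E\big\langle(\nabla F(tZ)-\nabla F(tZu))a,\ Oc\big\rangle .$$
As $t\to\infty$, the convex functions $t^{-1}F(t\,\cdot)$ converge to $\psi$, so their gradients converge almost everywhere. The covariance thus tends to $\langle a-ua,c\rangle$, and $|a-ua|\le\lim|x_n-h_nx_n|$. As the sequence $(h_n)$ was arbitrary,
$$\lim\ \sup_{h\in G_n}\big(|a-\rho_n(h)a|-|x_n-hx_n|\big)\le0.\tag{18}$$

Finally, $\xi_g=\langle y,\rho_n(g)a\rangle$ is a field on $G_n$ of rank at most $r$ and variance at most $1$. Its maximum tends in $L^2$ to $\max_{u\in K}\langle y,ua\rangle$, and $W(\bar F_n,F)\to0$. By (17) and (18) it satisfies (5) and (6) for infinitely many $n$, a contradiction. ∎

**Theorem 6.** *For every $\varepsilon>0$ there is a $\delta>0$ with the following property. Let $|x|=1$, $1/\delta\le\beta\le\infty$ and $F=F_x^\beta$. Suppose that either*

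(i) *$G$ has no nontrivial continuous orthogonal representation of dimension at most $1/\delta$, or*

(ii) *$G$ is generated by involutions $s$ with $\int\|X_{sg}-X_g\|_2^2\,dg\le\delta$.*

*Then $W(\bar F,N(0,\operatorname{Var}F))\le\varepsilon$.*

*Proof.* Take $R$ and $\xi_g=\langle y,\rho(g)a\rangle$ from Theorem 2, with $\delta\le\min(1,\varepsilon^2)/R$. In case (i), $\rho$ is trivial and $\max\xi$ is normal.

In case (ii), split $\rho$ into irreducible components. Let $a_j$ be the part of $a$ in a nontrivial component, of dimension $r_j$. Some generator $s$ has the eigenvalue $-1$ there. By Schur's lemma, $\rho(g)a_j$ has covariance $|a_j|^2I/r_j$ under the Haar measure. Hence, by (5),
$$4|a_j|^2/r_j\le\int\|\xi_{sg}-\xi_g\|_2^2\,dg\le(\sqrt\delta+\varepsilon/r)^2 .$$
Thus $\sum_j|a_j|^2\le\varepsilon^2$. By (4), deleting these components changes the centred maximum by at most $\varepsilon$ in $L^2$, and what remains is normal.

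In both cases $\bar F$ is within $2\varepsilon$ of a centred normal law, hence within $4\varepsilon$ of $N(0,\operatorname{Var}F)$. Replace $\varepsilon$ by $\varepsilon/4$. ∎

*Remark 1.* The involutions in (ii) cannot be replaced by arbitrary elements. A generator of $\mathbb Z/n\mathbb Z$, acting on the plane by the rotation through $2\pi/n$, moves the field by $O(1/n)$. The maximum nevertheless tends to $|J|$.

*Remark 2.* For a sequence of groups, the maxima of all fields of variance $1$ are asymptotically normal (possibly degenerate) if and only if the sequence is quasirandom, i.e. the least dimension of a nontrivial representation tends to infinity.

*Proof.* Sufficiency is Theorem 6. Conversely, take a unit vector $x$ in a nontrivial irreducible representation of dimension $r$. Since $\int gx\,dg=0$, we have $0\le F_x^\infty\le|J|$. Moreover $F_x^\infty$ is the product of $|J|$ and an independent factor which is at least $\langle J/|J|,x\rangle^+$. So its variance is bounded below in terms of $r$. The negative part of a normal variable with the same mean and variance then has a norm bounded below in terms of $r$. ∎

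## 3. Applications

**1. Spin glasses.** Let $V$ be a finite set. For $e\subset V$ let $x_e\ge0$, and let the $J_e$ be independent standard normal variables. The fields on $\{-1,1\}^V$ are exactly the Hamiltonians
$$X_\sigma=\sum_{e\subset V}x_eJ_e\sigma_e,\qquad\sigma_e=\prod_{v\in e}\sigma_v.\tag{19}$$
Up to sign and an additive constant, $F=F_x^\beta$ is the usual free energy, or the ground state energy if $\beta=\infty$. Put
$$w=\sum_ex_e^2,\qquad w_v=\sum_{e\ni v}x_e^2 .$$

**Theorem 7.** *For every $\varepsilon>0$ there is a $\delta>0$ with the following property. If $\beta\sqrt w\ge1/\delta$, then $\bar F/\sqrt w$ is within $\varepsilon$, in the distance $W$, of the centred maximum of a Hamiltonian of the form (19) on the set $\{v:w_v>\delta w\}$. If this set is empty, the approximating law is normal.*

*Moreover, for a universal $c_0>0$ and all $\beta\in(0,\infty]$,*
$$\operatorname{Var}F\ge c_0\sum_{e\ne\emptyset,\ x_e>0}x_e^4\,\min\Big(\beta^2,\max_{v\in e}w_v^{-1}\Big).\tag{20}$$

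*Proof.* For the first statement we can suppose $w=1$. The field $\xi$ of Theorem 2 has the form (19) with at most $r$ nonzero coefficients $a_e$. Suppose that $e$ contains a spin $v$ with $w_v\le\delta$. Applying (5) to the flip of $v$ gives $2a_e\le2\sqrt\delta+\varepsilon/r$. By (4), deleting all such terms costs at most $\sqrt{R\delta}+\varepsilon/2$. It remains to take $\delta$ small and to rename $\varepsilon$.

For (20), which is a bound of the type found in [WeA90], we can suppose $\beta<\infty$. Bessel's inequality for the system $(J_e^2-1)/\sqrt2$ gives $\operatorname{Var}F\ge\frac12\sum_e(E\,\partial_e^2F)^2$. Let $F^\pm$ be the free energies restricted to $\sigma_e=\pm1$, and let $u=(F^+-F^-)/2$. Then $\partial_e^2F=\beta x_e^2\cosh^{-2}(\beta u)$.

Fix $v\in e$ and all couplings not containing $v$. Changing the signs of the other couplings exchanges $F^+$ and $F^-$. So $u$ is an odd $\sqrt{w_v}$-Lipschitz function of them. By the Gaussian isoperimetric inequality, $|u|$ is stochastically smaller than $\sqrt{w_v}\,|N|$ with $N$ standard normal. Hence, for a universal $c>0$,
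$$E\,\partial_e^2F\ge\beta x_e^2\,E\cosh^{-2}(\beta\sqrt{w_v}N)\ge c\,x_e^2\min(\beta,w_v^{-1/2}).\qquad∎$$

Thus, when $\beta\sqrt w\to\infty$ and $\max_vw_v=o(w)$, superconcentration is the only obstruction to the CLT. It does occur, for instance in the Sherrington–Kirkpatrick model without external field [C14]. Inequality (20) excludes it in two large classes.

**Corollary 8.** *Let $|V|=n\to\infty$ and let $\beta_n\in(0,\infty]$ be bounded away from $0$. Then $\bar F/\operatorname{sd}F$ converges in law to $N(0,1)$ in each of the following cases.*

(a) *$x_e$ is the indicator of the edge set of a graph with no isolated vertex, $O(n)$ edges and maximal degree $o(n)$.*

(b) *$x_\emptyset=0$, the $w_v$ are uniformly bounded, and the Gaussian external field is present: $x_{\{v\}}\ge h$ for a fixed $h>0$ and all $v$.*

*Proof.* In both cases $w$ is of order $n$ and $\max_v w_v=o(n)$. By (20), $\operatorname{Var}F\ge cn$. In (a) use $\sum_e\max_{v\in e}1/\deg v\ge n/2$, and in (b) keep only the singletons. Now apply Theorem 7. ∎

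Case (a) requires neither amenability nor symmetry of the graphs. It covers every sequence of bounded degree expanders, as well as the Gaussian Edwards–Anderson model in all dimensions. Case (b) allows arbitrary variance profiles, among them bipartite, multi-species and odd $p$-spin models.

The condition on the maximal degree in (a) cannot be dropped. For the complete bipartite graph $K_{2,n}$,
$$F^\infty=\max\Big(\sum_i|J_i+J_i'|,\ \sum_i|J_i-J_i'|\Big),$$
and the limit is the centred maximum of two independent normal variables.

**2. Orthomartingale approximation and invariance principle.** On $\mathbb Z^d$, inequality (4) alone reduces the free energy to the setting of [V17]. Let $x_e$ be translation invariant weights on the finite nonempty subsets of $\mathbb Z^d$, with $0<w_0<\infty$. Attach $J_e$ to the lexicographically first point of $e$. This gives a Bernoulli action with shift operators $U_{\underline i}$ and a completely commuting filtration.

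Fix $\beta\in(0,\infty]$. Let $\Lambda_{\underline n}=\{\underline i:\underline1\le\underline i\le\underline n\}$, $|\underline n|=n_1\cdots n_d$ and $S_{\underline n}(f)=\sum_{\underline i\in\Lambda_{\underline n}}U_{\underline i}f$. Let $F_{\underline n}$ be the free energy of the terms $e\subset\Lambda_{\underline n}$.

**Theorem 9.** *There is a nonzero orthomartingale difference $m\in L^2$ such that, as $\min_qn_q\to\infty$,*
$$\|\bar F_{\underline n}-S_{\underline n}(m)\|_2=o(|\underline n|^{1/2}).\tag{21}$$
*The processes $|\underline n|^{-1/2}\bar F_{([n_1t_1],\dots,[n_dt_d])}$ converge weakly in $D[0,1]^d$ to $\|m\|_2$ times a Brownian sheet.*

*Proof.* Let $f_\ell$ be $\ell^{-d}$ times the centred free energy of the cube $\{0,\dots,\ell-1\}^d$. Take one of the $\ell^d$ grids of cubes of side $\ell$, and delete all terms not lying in a grid cube contained in $\Lambda_{\underline n}$. The free energy becomes a sum over these cubes. On average over the grids, the sum of the deleted $x_e^2$ is at most $(\eta_\ell+o(1))|\underline n|$, where
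$$\eta_\ell=\sum_{e\ni0}x_e^2\min\big(1,d\operatorname{diam}(e)/\ell\big)\to0\qquad(\ell\to\infty).$$
Applying (4) and averaging over the grids, we get
$$\|\bar F_{\underline n}-S_{\underline n-(\ell-1)\underline1}(f_\ell)\|_2^2\le(\eta_\ell+o(1))|\underline n| .$$

The function $f_\ell$ is centred and depends on finitely many coordinates. So it is regular and has finitely many nonzero martingale projections. By [V17, Theorem 2] it has the decomposition (2) in $L^2$. Let $m_\ell$ be the term with $S=\{1,\dots,d\}$. Every other term telescopes in at least one direction and is orthogonal in the remaining ones. Hence
$$\limsup|\underline n|^{-1/2}\|\bar F_{\underline n}-S_{\underline n}(m_\ell)\|_2\le\sqrt{\eta_\ell}.$$
By orthogonality, $\|m_\ell-m_{\ell'}\|_2\le\sqrt{\eta_\ell}+\sqrt{\eta_{\ell'}}$. The limit $m$ of the $m_\ell$ satisfies (21), and $m\ne0$ by (20).

The invariance principle holds for square integrable orthomartingale differences of a Bernoulli action [VWa14], so (21) gives the finite dimensional convergence. By (4), the increments of our processes between grid points $t,t'$ are subgaussian with variance parameter $w_0\sum_q|t_q-t'_q|$. Dudley's entropy bound gives tightness. ∎
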